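\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\oM}{\overline{M}{}^{\mathrm{slc}}}
\newcommand{\sm}{^{\mathrm{sm}}}
\newcommand{\wt}{\widetilde}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Connected components of KSBA moduli]
{Arbitrary finite fundamental groups in one\\
connected component of the KSBA moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

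\begin{document}

\begin{abstract}
We prove that any finitely many finite groups are the fundamental groups of
surfaces of general type lying in a single connected component of the moduli
space of stable surfaces. For simply connected surfaces we prove the same
statement for the divisibility of the canonical class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The moduli space of surfaces of general type with given $K^2$ and $\chi$ can
have many connected components. The two classical invariants which separate
them are the fundamental group and the divisibility of the canonical class
\cite{Cat86}. The KSBA moduli space $\oM$ of stable surfaces
\cite{KSB88,Kol23} compactifies all of these components at once. The closures
of a few of them have been described explicitly, among them those of the
Burniat surfaces, by Alexeev--Pardini \cite{AP24} and Alexeev--Hu \cite{AH23}.
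This leaves a global question: which components become connected to each other
through the boundary?

Manetti \cite{Man01} found arbitrarily many components whose closures are
joined by surfaces with $\frac14(1,1)$ singularities. Smooth surfaces joined in
this way are diffeomorphic. The closest earlier result that we know is due to
Rana and Rollenske \cite{RR24}. They proved that the closures of the two
components of Horikawa surfaces with $K^2=8\ell$ meet. Both components consist
of simply connected surfaces, and for odd $\ell$ only one of them consists of
spin surfaces.

We show that neither finite fundamental groups nor the divisibility of $K$
present any obstruction. We say that a minimal surface of general type
\emph{lies in} a subset of $\oM$ if its canonical model does.

\begin{theorem}\label{thm:finite}
Let $G_1,\dots,G_l$ be finite groups. Then there are minimal surfaces of general
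type $S_1,\dots,S_l$ with $\pi_1(S_j)\simeq G_j$ which lie in one connected
component of $\oM$.
\end{theorem}

This is a special case of a theorem on orbifold groups. Let $V$ be a smooth
connected projective variety and $D=\sum D_i$ a simple normal crossing divisor.
Let $\gamma_i$ be a meridian of the irreducible component $D_i$. For a vector
$m=(m_i)$ of positive integers put
\[
 \Gamma(V,D;m)=\pi_1(V\setminus D)/\nc{\gamma_i^{m_i}} .
\]

\begin{theorem}\label{thm:orbifold}
For any pair $(V,D)$ as above and any vectors $m^{(1)},\dots,m^{(l)}$, there are
minimal surfaces of general type $S_1,\dots,S_l$ with
$\pi_1(S_j)\simeq\Gamma(V,D;m^{(j)})$ which lie in one connected component of
$\oM$.
\end{theorem}

The irregularity is locally constant on $\oM$, because slc singularities are Du
Bois \cite{KK10}. For the following groups this is the only constraint.

\begin{corollary}\label{cor:fuchsian}
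Let each of $G_1,\dots,G_l$ be a finite group or a cocompact Fuchsian group.
They are the fundamental groups of minimal surfaces of general type lying in one
connected component of $\oM$ if and only if they have the same first Betti
number.
\end{corollary}

For a simply connected minimal surface $S$ of general type, let $r(S)$ be the
largest integer dividing $K_S$ in $H^2(S,\bZ)$.

\begin{theorem}\label{thm:div}
Let $r_1,\dots,r_l$ be positive integers. Then there are simply connected
minimal surfaces of general type $S_1,\dots,S_l$ with $r(S_j)=r_j$ which lie in
one connected component of $\oM$.
\end{theorem}

If the $r_j$ are distinct and have the same parity, then the $S_j$ are
homeomorphic by \cite{Fre82} and have distinct oriented diffeomorphism types by
\cite{FM97}. So one connected component of $\oM$ can contain arbitrarily many
smooth structures on one topological $4$-manifold.

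The idea of the proofs can be seen on Burniat surfaces. One passes from degree
$6$ to degrees $d=5,4,3$ by acquiring points of type $\frac14(1,1)$ and
resolving them. This changes the infinite fundamental group into
$Q_8\times\bZ_2^{d-2}$ \cite{BC09}, but it also changes $K^2$. More generally, a
Wahl singularity $\frac1{n^2}(1,n-1)$ has a $\bQ$-Gorenstein smoothing whose
Milnor fiber has fundamental group $\bZ_n$, and also deformations with simply
connected fibers, on the Artin component \cite{Pin74,Wah81,KSB88}. The latter do
not preserve $K^2$. They can however preserve $(K+\Theta)^2$, where $\Theta$ is
a curve with a node at the singular point. We glue two copies of the surface
along $\Theta$, and then both deformations have Gorenstein slc fibers.

That log canonical singularities can have topologically different smoothings is
well known \cite{LW86}. The difficulty is to realize both local deformations on
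one projective surface with a prescribed group, since such a surface may have
local-to-global obstructions. In Section~\ref{sec:local} we obtain both
deformations by blowing up a \emph{constant} family, so that no obstruction
arises. The passage from orbifolds to varieties in Section~\ref{sec:stable}
follows the complete intersection method of Godeaux--Serre \cite{Ser58} and
Kresch--Vistoli \cite{KV04}.

The ground field is $\bC$. All the stable surfaces in our connecting families
are Gorenstein. The construction does not control $K^2$ and $\chi$, so it says
nothing about surfaces with small invariants, such as those with $p_g=0$.

\section{Definition of marked surfaces}\label{sec:marked}

A stable surface is a connected projective surface with slc singularities and
ample canonical class. We denote by $\oM$ the coarse moduli space of all stable
surfaces, as constructed in \cite{Kol23}. By a \emph{disk} we mean a closed disk
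$B\subset\bC$. A family over $B$ is a flat projective holomorphic family defined
over a neighborhood of $B$.

\begin{definition}\label{def:marked}
A \emph{marked surface} $(X,D,A)$ consists of a connected projective Gorenstein
slc surface $X$, an ample line bundle $A$, and an ordered sum
$D=D_1+\dots+D_k$ of effective Cartier divisors, which may be empty or
disconnected. Near every point of $D$ we require one of the following.
\begin{enumerate}
\item $X$ is smooth, and the $D_i$ through the point are distinct coordinate
axes.
\item $X=\{ab=0\}\subset\bC^3_{a,b,c}$, and exactly one $D_i$ passes through the
point, with equation $c=0$.
\end{enumerate}
A \emph{family of marked surfaces} is a family over a disk, with relative
Cartier divisors and a line bundle, all of whose fibers are marked surfaces. Two
marked surfaces are \emph{linked} if they are joined by a finite sequence of
such families in which consecutive families have a marked fiber in common.
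\end{definition}

We do not ask $K_X$ to be ample. If $X$ has only Du Val singularities, then $D$
lies in the smooth locus $X\sm$, and for $n\ge1$ we put
\[
 \pi_1(X,D;n)=\pi_1(X\setminus D)/\nc{\gamma^n},
\]
where $\gamma$ runs over the meridians of the irreducible components of $D$.

We use the following consequences of van Kampen's theorem without comment.
Putting a divisor back into a smooth variety kills the meridians of its
components. Putting back an isolated singular point kills its local fundamental
group. A full or partial resolution of a Du Val point does not change $\pi_1$.

We also need the Lefschetz theorem of Goresky and MacPherson.

\begin{theorem}[{\cite[II.1.1]{GM88}}]\label{thm:lefschetz}
Let $U$ be a smooth connected variety of dimension $d\ge2$ and
$\varphi\colon U\to\bP^N$ a morphism. Suppose that for each $e\ge0$ the set of
points with an $e$-dimensional fiber is empty or has dimension at most $d-2e$.
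Then for a general hyperplane $H$ the pair $(U,\varphi^{-1}H)$ is
$(d-1)$-connected.
\end{theorem}

The hypothesis holds for embeddings, and for generically finite maps from
surfaces.

\section{From marked surfaces to stable surfaces}\label{sec:stable}

\begin{lemma}\label{lem:sections}
Let $\cY\to B$ be a family over a disk whose fibers $Y_b$ are connected and
Cohen--Macaulay of dimension $c+2$, with $c\ge1$. Let $Z\subset\cY$ be a closed
analytic subset such that each $Z_b$ has codimension at least $3$ in $Y_b$ and
$Y_b\setminus Z_b$ is Gorenstein and slc. Let $M$ be a line bundle such that
each $M_b$ is very ample without higher cohomology, and $K_{Y_b}+cM_b$ is
$\bQ$-Cartier and ample.

Then for every $b$, the intersection of $c$ general members of $|M_b|$ is a
Gorenstein stable surface. As $b$ varies, these surfaces lie in one connected
component of $\oM$.
\end{lemma}

\begin{proof}
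The spaces $H^0(Y_b,M_b)^{\oplus c}$ form a vector bundle over $B$. Let $\Omega$
be the set of tuples whose zero scheme is two-dimensional, disjoint from $Z$,
and slc. These zero schemes are connected and Gorenstein, and their canonical
classes are ample by adjunction. They form a flat family over $\Omega$.

Being slc is an open condition in flat proper families of Gorenstein surfaces
\cite{KSB88,Kol23}, so $\Omega$ is open. By Bertini's theorem each $\Omega_b$ is
a nonempty Zariski open subset of a vector space. Hence $\Omega$ is connected.
It maps continuously to the open subscheme of a Hilbert scheme which
parameterizes Gorenstein stable surfaces, and so to $\oM$.
\end{proof}

\begin{proposition}\label{prop:stable}
Let $(X_j,D^j,A_j)$, $j=1,\dots,l$, be linked marked surfaces with only Du Val
singularities, and let $n\ge1$. Then there are minimal surfaces of general type
$S_j$ with $\pi_1(S_j)\simeq\pi_1(X_j,D^j;n)$ which lie in one connected
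component of $\oM$.
\end{proposition}

\begin{proof}
Adding an empty divisor if necessary, we assume $k\ge1$. To a marked surface
$(X,D,A)$ we attach a projective morphism $Y\to X$. Over an open set where $D_i$
has the equation $\delta_i$, put
\[
 Y=\bigl(\{\rho_1^n=\delta_1,\dots,\rho_k^n=\delta_k\}\times(\bP^3)^k\bigr)
   \big/\mu_n^k .
\]
Here the $i$-th copy of $\mu_n$ acts on $\rho_i$ and on the $i$-th copy of
$\bP^3$ by
\[
 \rho_i\mapsto\zeta\rho_i,\qquad
 [a_0:a_1:b_0:b_1]\mapsto[a_0:a_1:\zeta b_0:\zeta b_1].
\]
When $\delta_i$ is multiplied by a unit $g$, we multiply $\rho_i,b_0,b_1$ by a
local $n$-th root of $g$. The map on quotients does not depend on the root, so
the pieces glue. The bundle $\cO(n,\dots,n)$ descends to a line bundle $N$ on
$Y$ which is ample over $X$.

By Definition~\ref{def:marked}, the cover $\{\rho_i^n=\delta_i\}$ is smooth or
normal crossing over $D$, and it is \'etale over $X\setminus D$. So it is
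Gorenstein and slc. A point with nontrivial stabilizer satisfies, for some $i$,
the equation $\rho_i=0$ and either $a_0=a_1=0$ or $b_0=b_1=0$. Thus the image
$Z\subset Y$ of the non-free locus has codimension at least $3$. Moreover, $Y$
is Cohen--Macaulay, $nK_Y$ is Cartier, and $Y\setminus Z$ is Gorenstein and slc.

The construction applies to families of marked surfaces. It preserves flatness
and commutes with passing to a fiber, since invariants of a finite group form a
direct summand. Apply it to the finitely many families which link the given
surfaces. Choose $p$ such that $N\otimes A^p$ is relatively ample on all of
them, and let $M$ be a high power of this bundle. By Lemma~\ref{lem:sections},
with $c=3k$, general complete intersection surfaces $X_j'\subset Y_j$ lie in one
connected component of $\oM$.

It remains to compute $\pi_1(X')$ when $X$ has Du Val singularities. Let
$Y^\circ$ be the part of $Y\setminus Z$ over $X\sm$; it is smooth. Over
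$X\sm\setminus D$ it is a fiber bundle with the simply connected fiber
$(\bP^3)^k$. Over each irreducible component of $D$ it has one divisor, whose
meridian maps to $\gamma^n$. Therefore
\[
 \pi_1(X'\cap Y^\circ)\simeq\pi_1(Y^\circ)
 \simeq\pi_1(X\sm\setminus D)/\nc{\gamma^n},
\]
the first isomorphism being given by Theorem~\ref{thm:lefschetz}. The surface
$X'$ meets the fiber over a singular point of $X$ transversally in a nonempty
finite set, and $X'\to X$ is a local isomorphism at those points. So $X'$ has Du
Val singularities, and putting them back kills exactly the local groups of $X$.
Thus $\pi_1(X')\simeq\pi_1(X,D;n)$. We take $S_j$ to be the minimal resolution
of $X'_j$.
\end{proof}

\section{Two modifications of a Du Val point}\label{sec:local}

Fix $n\ge2$. Let $(W,P)$ be a surface germ of type $A_{n-1}$. It is the quotient
of $\bC^2$ by the action $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$ of $\mu_n$, and its
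functions are generated by
\[
 x=u^n,\quad y=uv,\quad w=v^n,\qquad\text{with } xw=y^n .
\]
Let $\theta$ be an element of the maximal ideal which is general modulo its
square. On $\bC^2$ it defines two smooth transversal branches, each preserved by
$\mu_n$. So $\theta=uv$ in suitable equivariant coordinates. After the further
equivariant substitution $v\mapsto v+u^{n-1}$ we have
\[
 \theta=uv+u^n=y+x .
\]

Let $B$ be a small disk around $t=0$. On $W\times B$ put $\tau=\theta-t$ and
$\Theta=\{\tau=0\}$, and consider the ideals
\begin{equation}\label{eq:ideals}
 I^+=(w,\ \tau^n),\qquad I^-=(w,\ x^{n-1}\tau).
\end{equation}
Let $q(t)\in\Theta_t$ be the point $x=t$, $y=w=0$. The ideal $I^+$ vanishes
along the section $q$, and $I^-$ vanishes along $q$ and $P\times B$. For $t\ne0$,
the functions $s=y/x$ and $\tau$ are coordinates on $W$ at $q(t)$.

Let $\cT^\pm\to W\times B$ be the normalized blowup of $I^\pm$. It is flat over
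$B$, and we denote its fibers by $T^\pm_t$.

\begin{lemma}\label{lem:local}
The two modifications have the following properties.
\begin{enumerate}
\item For $t\ne0$, the surface $T_t^+$ is the blowup of $W$ at $q(t)$. The
surface $T_t^-$ is obtained from $W$ by blowing up the ideal $(s^n,\tau)$ at
$q(t)$ and extracting one curve of the minimal resolution of $P$.
\item The central fibers $T_0^+$ and $T_0^-$ are the same normal surface $T_0$
over $W$, and $I^+\cO_{T_0}=I^-\cO_{T_0}$.
\item The strict transform of $\Theta$ maps isomorphically to $\Theta$; we denote
it by the same letter. For every $t$, the divisor $K_{T_t^\pm}+\Theta_t$ is the
pullback of $K_W+\Theta_t$. It is Cartier, and the pair $(T_t^\pm,\Theta_t)$ is
log canonical.
\item There is a section $\Sigma^\pm$ of $\cT^\pm\to B$, disjoint from $\Theta$,
along which the family is the product of $B$ and an $A_{n-1}$ singularity. One
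has $\Sigma^+(0)=\Sigma^-(0)$. For $t\ne0$, the point $\Sigma^+(t)$ lies over
$P$ and the point $\Sigma^-(t)$ lies over $q(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The fibers with $t\ne0$.} Near $q(t)$ the function $x$ is a unit and
$w=x^{n-1}s^n$. So $I^+=(s^n,\tau^n)$ and $I^-=(s^n,\tau)$ in the coordinates
$s,\tau,t$. Near $(P,t)$ the function $\tau$ is a unit, so $I^+$ is trivial and
$I^-=(w,x^{n-1})$. Along the $i$-th exceptional curve of the minimal resolution
of $P$, the functions $w$ and $x^{n-1}$ have orders $n-i$ and $(n-1)i$. These are
equal for $i=1$, so the normalized blowup of this monomial ideal extracts exactly
the first curve. This proves (1).

The exceptional curve over $q(t)$ has discrepancy $1$ for the sign $+$, and $n$
for the sign $-$. In each case this is also the order of $\tau$ along it. The
modification over $P$ is crepant. Hence $K_{T_t^\pm}+\Theta_t$ is the pullback of
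$K_W+\Theta_t$.

\smallskip
\emph{The central fiber of $\cT^+$.} The functions $u,v,\tau$ are coordinates on
$\bC^2\times B$, and the integral closure of $(v^n,\tau^n)$ is $(v,\tau)^n$.
Thus $\cT^+$ is the $\mu_n$-quotient of the blowup of $(v,\tau)$. Its central
fiber $T_0$ is the quotient of the blowup $\widehat T_0$ of $\bC^2$ at the ideal
$(v,\theta)=(v,u^n)$. The charts of $\widehat T_0$ are
\[
 \{vb=u^n\}\subset\bC^3_{u,v,b}
 \qquad\text{and}\qquad
 \bC^2_{u,a},\quad v=u^na .
\]
The group acts freely outside the two origins. So $T_0$ is normal and has two
singular points. The first is of type $\frac1{n^2}(1,n-1)$ and lies on the strict
transform of $\Theta_0$. The second, which we call $Q$, is of type $A_{n-1}$ and
does not lie on it.

Along the exceptional curve of $\widehat T_0$, the functions $u,v,\theta$ have
orders $1,n,n$, and the discrepancy is $n$. So $K_{T_0}+\Theta_0$ is the pullback
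of $K_W+\Theta_0$. The pair $(W,\Theta_0)$ is log canonical, being the quotient
of a normal crossing pair by a group acting freely in codimension one.

In the chart $v=\tau\alpha$ of the blowup of $(v,\tau)$ we have
$t=u^n+\tau(u\alpha-1)$. So $u,\alpha,t$ are coordinates near the origin, of
weights $1,-1,0$. The section $\Sigma^+=\{u=\alpha=0\}$ passes through $Q$ and is
as in (4).

\smallskip
\emph{The central fiber of $\cT^-$.} We view $W\times B$ as a subset of the toric
variety $\{xw=y^n\}\times\bC_\tau$. The ideal $I^-$ is monomial, so $\cT^-$ is
locally toric. Hence $\cT^-$ and its Cartier divisor $T_0^-$ are Cohen--Macaulay.

The chart where $\beta=w/(x^{n-1}\tau)$ is regular has the ring
\begin{equation}\label{eq:chart}
 \bC[x,s,\tau,\beta]/(\tau\beta-s^n),\qquad y=xs,\quad w=x^{n-1}s^n .
\end{equation}
Indeed, this ring is normal, and it is finite and birational over the
corresponding chart of the blowup. The preimage $C$ of $(P,0)$ is finite over
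$\bP^1_\beta$, and in this chart it is the line $x=s=\tau=0$. Since
$t=x(1+s)-\tau$, near this line we may use $t$ as a coordinate in place of $x$.
So the family is there the product of $B$ and $\{\tau\beta=s^n\}$.

It follows that $T_0^-$ is smooth outside finitely many points, hence normal. It
has no component contained in the curve $C$. So it is the normalized blowup of
$W$ at the ideal $(w,x^{n-1}\theta)$.

On $\bC^2$ this ideal generates $(v^n,\ u^{n^2}+u^{n^2-n+1}v)$. In the two charts
of $\widehat T_0$ it becomes
\[
 v^n\cdot(1,\ b^n+ub^{n-1})=(v^n),
 \qquad
 u^{n^2}\cdot(a^n,\ 1+ua)=(u^{n^2}).
\]
Thus it generates the relatively ample invertible ideal
$(v,u^n)^n\cO_{\widehat T_0}$, as does $I^+$. Consequently $T_0$ is finite and
birational over the blowup of $(w,x^{n-1}\theta)$. This proves (2).

Put $\Sigma^-=\{s=\tau=\beta=0\}$ in the chart \eqref{eq:chart}.

\smallskip
\emph{The divisor $\Theta$.} It is isomorphic to a neighborhood of $P$ in $W$, so
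it is normal. Both ideals restrict to the principal ideal $(w)$ on it. Hence its
strict transform is finite and birational over $\Theta$, and so isomorphic to
it. The ratio of the second generator in \eqref{eq:ideals} to $w$ vanishes on the
strict transform, which is therefore disjoint from $\Sigma^\pm$. In particular,
$\Sigma^-(0)$ is a singular point of $T_0$ outside $\Theta_0$, so it equals $Q$.
This finishes (3) and (4).
\end{proof}

\begin{remark}
For $t\ne0$ the two modifications lower $K^2$ by $1$ and by $n$, so $\cT^-$ is
not $\bQ$-Gorenstein. The useful feature is (4). Going through $T_0$ moves the
distinguished $A_{n-1}$ point from $P$, where its local group may be nontrivial
in the global fundamental group, to a position over a smooth point of $W$, where
it cannot be.
\end{remark}

\section{Doubles and their smoothings}\label{sec:doubles}

Let $W$ be a normal projective surface whose singular points $P_1,\dots,P_e$ are
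all of type $A_{n-1}$, with $n\ge2$. Let $D\subset W\sm$ be a simple normal
crossing divisor, possibly empty. Put
\[
 \Pi=\pi_1(W\sm\setminus D)/\nc{\gamma^n},
\]
and let $\Pi_j\subset\Pi$ be the image of the local fundamental group of $P_j$,
defined up to conjugacy.

\begin{proposition}\label{prop:doubles}
For each $\epsilon\in\{+,-\}^e$ there is a marked surface
$(X^\epsilon,D^\epsilon,A^\epsilon)$ with Du Val singularities, such that the
following hold.
\begin{enumerate}
\item These marked surfaces are all linked. The linking families carry line
bundles $H_1,\dots,H_e$ which agree on the common fibers.
\item $\pi_1(X^\epsilon,D^\epsilon;n)\simeq\Pi/\nc{\Pi_j:\epsilon_j=-}$.
\item If $W$ is rational, then the minimal resolution $\wt X^\epsilon$ is simply
connected. The class of $H_j$ in $H^2(\wt X^\epsilon,\bZ)$ is divisible by $n$ if
$\epsilon_j=+$, and is primitive if $\epsilon_j=-$.
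\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1.} We globalize Section~\ref{sec:local}. Fix a very ample line bundle
$A_0$ on $W$ and an integer $m>en$. Let $f$ be a general section of $A_0^m$
vanishing at all $P_j$, and let $g$ be a section vanishing at none of them. Put
$\Theta_t=\{f=tg\}$ for $t$ in a small disk $B$. Outside the $P_j$, these curves
are smooth, transversal to $D$, and miss the nodes of $D$.

At each $P_j$ take $\theta=f/g$ and form the ideal $I^{\epsilon_j}$. For small $B$
its zero set is closed in $W\times B$, so it extends to an ideal sheaf $I_j$
which is trivial elsewhere. Take the normalized blowup of $\prod I_j$, and then
resolve simultaneously the $A_{n-1}$ singularities along the sections
$\Sigma^{\epsilon_j}$. We get a family $\cT^\epsilon\to B$ with fibers
$T_t^\epsilon$. It contains chains of exceptional divisors
$F_{j,1},\dots,F_{j,n-1}$, which are disjoint from $\Theta$ and from $D$. Put
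\begin{gather*}
 D_T=D+\sum_{j,i}F_{j,i},\qquad H_j=I_j\,\cO_{\cT^\epsilon},\\
 A=A_0^a\otimes\Bigl(\bigotimes_jH_j\Bigr)^{b}
   \otimes\cO\Bigl(-\sum_{j,i}i(n-i)F_{j,i}\Bigr).
\end{gather*}
The last factor has degree $2$ on every curve of each chain. So for $a\gg b\gg0$
the bundle $A$ is ample over $B$ for all $\epsilon$. By
Lemma~\ref{lem:local}(2) and (4), the central fiber, with $\Theta_0$, $D_T$, $A$
and the $H_j$, does not depend on $\epsilon$, once the chains are numbered by
their restrictions to it.

\smallskip
\emph{Step 2.} Let $\cX^\epsilon$ be two copies of $\cT^\epsilon$ glued by the
identity along $\Theta$. Its structure sheaf is given by
\[
 0\to\cO_{\cX^\epsilon}\to\cO_{\cT^\epsilon}\oplus\cO_{\cT^\epsilon}
 \to\cO_\Theta\to0 .
\]
By Lemma~\ref{lem:local}(3), the last term is flat over $B$ with reduced fibers.
Hence $\cX^\epsilon$ is flat over $B$, and its fibers are the doubles
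$T_t^\epsilon\cup_{\Theta_t}T_t^\epsilon$.

The same sequence on a fiber shows that the double is Cohen--Macaulay. It has
normal crossings in codimension one. Its dualizing sheaf consists of the pairs of
sections of $\omega_{T_t^\epsilon}(\Theta_t)$ with opposite residues. The latter
sheaf is invertible, and if $\eta$ generates it locally, then $(\eta,-\eta)$
generates the dualizing sheaf. So the double is Gorenstein. It is slc because
$(T_t^\epsilon,\Theta_t)$ is log canonical.

With the pullbacks of $D_T$ and $A$, the $\cX^\epsilon$ are thus families of
marked surfaces. They all have the same central fiber.

\smallskip
\emph{Step 3.} We smooth the double curve. Fix $t\ne0$ and write
$T=T_t^\epsilon$ and $L=\cO_T(\Theta_t)$. Let $\xi\subset W$ be the union of the
subschemes at the points $q_j(t)$ with ideal $(s,\tau)$ if $\epsilon_j=+$, and
$(s^n,\tau)$ if $\epsilon_j=-$. Then $L=A_0^m\otimes I_\xi\cO_T$. The length of
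$\xi$ is at most $en$, so $I_\xi\otimes A_0^{en}$ is globally generated.
Therefore $L$ is globally generated and big.

Let $\vartheta\in H^0(L)$ be the equation of $\Theta_t$, and let $h\in H^0(L^2)$
be general. Consider the double covers of $T$ given in the total space of $L$ by
\begin{equation}\label{eq:cover}
 z^2=\vartheta^2+\sigma h .
\end{equation}
For $\sigma=0$ this is the double of $T$. For all small $\sigma\ne0$ the branch
curve $R$ is a general member of $|L^2|$. It is smooth, irreducible and
transversal to $D_T$, and it misses the singular points of $T$ and of $D_T$. With
the pullbacks of $D_T$, $A$ and $H_j$, the covers \eqref{eq:cover} form a family
of marked surfaces. Let $(X^\epsilon,D^\epsilon,A^\epsilon)$ be a fiber with
$\sigma\ne0$. It has Du Val singularities, and (1) holds.

\smallskip
\emph{Step 4.} We compute the groups. We first claim that for every $n'\ge1$
\begin{equation}\label{eq:pi1cover}
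 \pi_1(X^\epsilon,D^\epsilon;n')\simeq\pi_1(T,D_T;n').
\end{equation}
Put $U=T\sm\setminus D_T$, and let $\gamma_R$ be a meridian of $R$. Choose a
tubular neighborhood $\mathcal N$ of $R$ in which $D_T$ is a union of fibers.
Then $\gamma_R$ is central in $\pi_1((\mathcal N\cap U)\setminus R)$. This group
surjects onto $\pi_1(U\setminus R)$ by Theorem~\ref{thm:lefschetz}, since
$\mathcal N$ contains other general members of $|L^2|$. So $\gamma_R$ is central
in $\pi_1(U\setminus R)$.

Let $\psi\colon\pi_1(U\setminus R)\to\{\pm1\}$ be the character of the cover. It
sends $\gamma_R$ to $-1$. The preimage of $U$ in $X^\epsilon$ therefore has the
fundamental group
\[
 \ker\psi/\langle\gamma_R^2\rangle\simeq
 \pi_1(U\setminus R)/\langle\gamma_R\rangle\simeq\pi_1(U).
\]
The cover is \'etale over the general points of $D_T$ and over the singular
points of $T$. So the remaining relations on the two sides correspond, which
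proves \eqref{eq:pi1cover}.

Now compare $\pi_1(T,D_T;n)$ with $\Pi$, using Lemma~\ref{lem:local}(1) and (4).
The part of $T\setminus D_T$ over a small ball around $q_j(t)$ is smooth, and it
contains the punctured ball as the complement of a curve. So it is simply
connected, and the modification at $q_j(t)$ has no effect for either sign.

If $\epsilon_j=+$, then $D_T$ contains the whole exceptional locus over $P_j$.
The meridians of its components lie in the local group $\bZ_n$, so their $n$-th
powers give no new relations. If $\epsilon_j=-$, then the preimage of a small
neighborhood of $P_j$ is a partial resolution, disjoint from $D_T$. It is simply
connected, so $\Pi_j$ is killed. This proves (2).

\smallskip
\emph{Step 5.} Suppose that $W$ is rational. Then the minimal resolution $\wt T$
of $T$ is simply connected, and so is $\wt X^\epsilon$, by \eqref{eq:pi1cover}
with $n'=1$.

If $\epsilon_j=+$, then $H_j=\cO_T(-nE)$, where $E$ is the exceptional curve over
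$q_j(t)$. If $\epsilon_j=-$, then $H_j$ has degree $1$ on the exceptional curve of
the blowup of $(s^n,\tau)$. So it is primitive on $\wt T$.

Suppose that in the second case the pullback of $H_j$ to $\wt X^\epsilon$ equals
$pN$ for a prime $p$. The class $N$ is of type $(1,1)$, so it is the class of a
unique line bundle, and this bundle is invariant under the covering involution.
The ramification curve is connected. Hence the involution has a lift to $N$, of
order two, which acts trivially on the fibers over that curve. Then $N$ descends
to $\wt T$, and $H_j$ is divisible by $p$ on $\wt T$. This contradiction
proves~(3).
\end{proof}

\section{Fundamental groups}\label{sec:groups}

We begin with Theorem~\ref{thm:orbifold}. Let $n\ge2$ be a common multiple of all
the entries $m_i^{(j)}$.

\smallskip
\emph{Step 1.} We may assume that $V$ is a surface. Indeed, we can multiply
$(V,D)$ by $\bP^2$, and then cut by general hyperplanes down to dimension two. By
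Theorem~\ref{thm:lefschetz}, this changes neither $\pi_1(V\setminus D)$ nor the
conjugacy classes of the meridians.

\smallskip
\emph{Step 2.} For every component $D_i$ and every $m$ in
$\{m_i^{(1)},\dots,m_i^{(l)}\}$, we create a singular point $P_{i,m}$ as follows.

Blow up a general point of $D_i$. Then, $m-1$ more times, blow up the
intersection of the last exceptional curve with the strict transform of $D_i$.
Add all the exceptional curves to $D$. The complement of $D$ is unchanged, and
the new meridians are $\gamma_i,\dots,\gamma_i^m$. Let $\Delta$ be the last curve,
whose meridian is $\gamma_\Delta=\gamma_i^m$.

At a general point of $\Delta$ choose coordinates $a,b$ with $\Delta=\{a=0\}$,
and blow up the ideal $(a,b^n)$. This time replace $D$ by its strict transform.
The blowup has one singular point $P_{i,m}$, with the equation $aa'=b^n$, and it
does not lie on $D$. The function $a$ has order $n$ along the new exceptional
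curve. So the preimage of a small ball, with $D$ and $P_{i,m}$ removed, has the
fundamental group $\langle\gamma_\Delta\rangle/\langle\gamma_\Delta^n\rangle$.
Its universal cover is obtained by extracting the $n$-th root of $a$, and this
cover is connected over a punctured neighborhood of $P_{i,m}$. Hence the local
group of $P_{i,m}$ maps onto this cyclic group.

Let $W$ be the resulting surface. In the notation of Section~\ref{sec:doubles},
\[
 \Pi=\pi_1(V\setminus D)/\nc{\gamma_i^n},\qquad
 \Pi_{i,m}=\langle\gamma_i^m\rangle .
\]

\smallskip
\emph{Step 3.} Let $\epsilon^{(j)}$ have the sign $-$ at the points $P_{i,m}$
with $m=m_i^{(j)}$, and the sign $+$ at all the others.
Proposition~\ref{prop:doubles} gives linked marked surfaces with
\[
 \pi_1\bigl(X^{\epsilon^{(j)}},D^{\epsilon^{(j)}};n\bigr)
 \simeq\Gamma(V,D;m^{(j)}).
\]
Proposition~\ref{prop:stable} now yields the surfaces $S_j$, and
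Theorem~\ref{thm:orbifold} is proved.

\begin{proof}[Proof of Theorem~\ref{thm:finite} and
Corollary~\ref{cor:fuchsian}]
Let $G$ be a finite group, acting on the sum of two copies of its regular
representation. The non-free locus has codimension at least $2$, so the quotient
$U$ of the free locus has $\pi_1(U)=G$. Write $U=V\setminus D$ with $V$ smooth
and projective and $D$ simple normal crossing. The variety $V$ is unirational,
hence simply connected \cite{Ser59}. Thus $\Gamma(V,D;m)$ equals $G$ when all
$m_i=|G|$, and it is trivial when all $m_i=1$.

A cocompact Fuchsian group of signature $(g;m_1,\dots,m_k)$ is $\Gamma(C,D;m)$,
where $C$ is a curve of genus $g$ and $D$ consists of $k$ points. Its first Betti
number is $2g$. We may enlarge $D$ by points of multiplicity $1$.

Suppose that each $G_j$ is finite or Fuchsian with $g=0$. We have found pairs
$(V_j,D^j)$, with $V_j$ simply connected, which give $G_j$ for suitable
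multiplicities. Let $(V,D)$ be their product. Use those multiplicities on the
$j$-th factor and the multiplicity $1$ on all other factors. The resulting group
is $G_j$, so Theorem~\ref{thm:orbifold} applies.

If the $G_j$ are Fuchsian with the same $g>0$, apply Theorem~\ref{thm:orbifold}
to one curve of genus $g$ with enough marked points. Conversely,
$b_1(\pi_1(S))=2h^1(\cO_S)$, and $h^1(\cO)$ is constant on a connected component
of $\oM$ by \cite{KK10}.
\end{proof}

\section{Divisibility of the canonical class}\label{sec:div}

We now prove Theorem~\ref{thm:div}. Let $n\ge2$ be a common multiple of
$r_1,\dots,r_l$.

\smallskip
\emph{Step 1.} Let $W$ be the blowup of $\bP^2$ at $l$ ideals of the form
$(a,b^n)$, supported at distinct points, and let $D$ be empty. Apply
Proposition~\ref{prop:doubles}, and let $X_j$ be the surface $X^\epsilon$ for
which only $\epsilon_j$ equals $-$. On all the linking families put
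$H=\bigotimes_i H_i^{r_i}$. By Proposition~\ref{prop:doubles}(3), in
$H^2(\wt X_j,\bZ)$ we have
\begin{equation}\label{eq:congruence}
 H\equiv r_jH_j \pmod n,\qquad H_j\text{ is primitive}.
\end{equation}

\smallskip
\emph{Step 2.} Each linking family $\cX\to B$ has Gorenstein fibers, so
$\omega_{\cX/B}$ is a line bundle. On $\cY=\cX\times\bP^1$ put
\[
 M=\bigl(H\otimes\omega_{\cX/B}^{-1}\otimes A^{np}\bigr)\boxtimes\cO(n+2).
\]
Then
\[
 \omega_{\cY/B}\otimes M=(H\otimes A^{np})\boxtimes\cO(n).
\]
For $p\gg0$, Lemma~\ref{lem:sections} applies to each of these finitely many
families, with $c=1$ and $Z$ empty. Thus general members
$X_j'\subset X_j\times\bP^1$ of $|M|$ lie in one connected component of $\oM$.
They have Du Val singularities. The minimal resolution $S_j$ of $X_j'$ is its
preimage in $\wt X_j\times\bP^1$.

\smallskip
\emph{Step 3.} The map given by $|M|$ on $\wt X_j\times\bP^1$ has fibers of
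dimension at most $1$, and the positive-dimensional fibers lie over finitely many
curves. By Theorem~\ref{thm:lefschetz}, the surface $S_j$ is simply connected and
the map
\[
 H_2(S_j,\bZ)\to H_2(\wt X_j,\bZ)\oplus H_2(\bP^1,\bZ)
\]
is surjective. So $r(S_j)$ is the greatest common divisor of $n$ and of the
values of $H\otimes A^{np}$ on $H_2(\wt X_j,\bZ)$. By \eqref{eq:congruence} it
equals $\gcd(n,r_j)=r_j$. This proves Theorem~\ref{thm:div}.

\end{document}
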